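\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\rope}{\mathcal{R}}
\newcommand{\KL}{\mathcal{K}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1:}}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Cot}{Cot}

\title{The ropelength of torus knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the minimal ropelength of the $(p,q)$-torus knot, $2\le p<q$, is of order $q\sqrt p$, with constants independent of $p$ and $q$. The lower bound exceeds those given by crossing number, braid index and stick number by an unbounded factor. It comes from the eta invariants of branched covers in which a meridian moves only a fraction of order $1/p$ of the sheets.
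\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A closed curve $\gamma$ in $\R^3$ is the centre line of a rope of radius $r$ as long as $r$ does not exceed its \emph{thickness}. According to Gonzalez and Maddocks \cite{GM} the thickness equals
\begin{equation}
\triangle[\gamma]:=\inf\big\{R(x,y,z)\,:\,x,y,z\in\gamma\text{ pairwise distinct}\big\},
\end{equation}
where $R$ is the circumradius. The amount of rope needed to tie a tame knot class $\KL$ is its \emph{ropelength}
\begin{equation}
\rope(\KL):=\inf_{\gamma\in\KL}\frac{\mathscr L(\gamma)}{\triangle[\gamma]},
\end{equation}
with $\mathscr L$ denoting length. The infimum is attained \cite{GMSM,CKS02}. Lagemann and von der Mosel \cite{LM} showed that the functional $\mathscr L/\triangle$ is a $\Gamma$-limit of discrete tangent-point energies on biarc curves, with a view to computing its minimizers. A computed curve, however, certifies only an upper bound. The value of $\rope(\KL)$ is not known for any nontrivial knot, and even its order of magnitude is known for few families. In terms of the crossing number, nontrivial knots satisfy
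\begin{equation}\label{eq:general}
c\,\Cr(\KL)^{3/4}\le\rope(\KL)\le C\,\Cr(\KL)\log^5\Cr(\KL)
\end{equation}
by the work of Buck and Simon \cite{BS} and of Diao, Ernst, Por and Ziegler \cite{DEPZ}.

The standard test family consists of the torus knots $T(p,q)$, where $2\le p<q$ are coprime. Their crossing number is $(p-1)q$; see \cite{Mur}. If $q$ is comparable to $p$, the left-hand side of \eqref{eq:general} is of order $p^{3/2}$, and torus knots of this kind were used to show that the exponent $3/4$ is sharp \cite{CKS98,DE98}. If $p=2$, the ropelength is of order $q$ by Diao's theorem on alternating knots \cite{D24}. Here we determine the order of magnitude for the whole family.

\begin{theorem}[Ropelength of torus knots]\label{thm:main}
There are absolute constants $c,C>0$ such that
\begin{equation}\label{eq:main}
c\,q\sqrt p\le\rope\big(T(p,q)\big)\le C\,q\sqrt p
\end{equation}
for all coprime integers $2\le p<q$. The same estimates hold for the least number of edges of a polygon of type $T(p,q)$ in the cubic lattice.
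\end{theorem}

Diao and Ernst \cite{DE04} constructed families realizing the growth exponents between $3/4$ and $1$. It turns out that torus knots already exhibit all of them.

\begin{corollary}[Growth exponents]\label{cor:exponents}
Let $t\ge1$. Along any sequence of torus knots with $q$ comparable to $p^t$, the ropelength is comparable to $\Cr^{(2t+1)/(2t+2)}$. For bounded $p$ it is comparable to $\Cr$.
\end{corollary}

The substance of Theorem \ref{thm:main} is the lower bound. We deduce it from an inequality that counts how often a lattice knot crosses the walls of a dyadic subdivision. A \emph{block of level $j$} in $\{0,\dots,2^J-1\}^3$ is a product of three sets of the form $\{2^ja,\dots,2^j(a+1)-1\}$ with $a\in\Z$.

\begin{theorem}[Cut inequality]\label{thm:cut}
Let $K$ be a lattice polygon of type $T(p,q)$ with vertices in $\{0,\dots,2^J-1\}^3$. For a block $Q$ let $k(Q)$ be the number of edges of $K$ with exactly one endpoint in $Q$. Then
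\begin{equation}\label{eq:cut}
pq\le C\Big(p^2+\sum_Q k(Q)\min\{k(Q),p\}\Big),
\end{equation}
where the sum extends over the blocks of all levels and $C$ is an absolute constant.
\end{theorem}

The idea is to thin out the knot. We construct a cover of $\Sp^3$ branched over $K$ in which a typical sheet is branched at only about one in $p$ strands. In the fibre product of this cover with itself, a sheet carries two independent selections of strands. We take an alternating sum of eta invariants in which a region cancels unless it contains strands of both selections. At most $6r^2$ strands enter a block of side $r$, so this rarely happens before $r$ reaches $\sqrt p$. The sum, normalized by the number of sheets, is therefore bounded by the length of $K$ divided by $p^{3/2}$, up to constants. On the other hand it can be computed from the Seifert fibration, and it is of order $q/p$.

As far as we know, the lower bounds available for torus knots come from crossing number, braid index \cite{D20} and stick number; see Klotz \cite{K26a,K26b} for recent estimates and \cite{KM} for numerical values. The first gives $(pq)^{3/4}$. The other two give at most a multiple of $q$, since the braid index is $p$ and the stick number is at most $2q$ \cite{Jin}. Theorem \ref{thm:main} improves on all of them by at least the factor $\min\{(q/p)^{1/4},p^{1/2}\}$. For $q$ of order $p^3$, for instance, it replaces $p^3$ by the sharp $p^{7/2}$.

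Several ingredients of the proof have predecessors. The estimate of eta invariants by volume is due to Cheeger and Gromov \cite{CG}, and Cha \cite{Cha} used estimates of this type to bound the complexity of lens spaces from below. Our control of the framing in Section \ref{sec:lower} resembles the comparison of signature and slope in \cite{DJLT}. Gromov and Guth \cite{GG} derived geometric lower bounds for knots from their branched covers. That a sphere meeting a torus knot in few points has an inessential side is central to Pardon's work on distortion \cite{Par}. The new elements are the sparsely branched covers and the cancellation in their fibre product.

Our constants are not explicit. We also leave open the corresponding question for iterated torus knots, and for the minimal tangent-point energies of finite exponent.

The paper proceeds as follows. Section \ref{sec:eta} collects what we need about eta invariants and branched covers. In Section \ref{sec:torus} we construct the covers of torus knots and compute their eta invariants. Section \ref{sec:multi} contains the main estimate, Theorem \ref{thm:multi}, which holds for every lattice knot. Theorem \ref{thm:cut} and the lower bound follow in Section \ref{sec:lower}, and the upper bound in Section \ref{sec:upper}. Appendix \ref{app} supplies the cut-and-paste properties of the eta invariant.

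\section{Eta invariants and branched covers}\label{sec:eta}

We write $a\lesssim b$ or $a=O(b)$ if $|a|\le Cb$ with an absolute constant $C$. Manifolds are compact, oriented and Riemannian, not necessarily connected, and their metrics are products near the boundary. A bar denotes reversal of orientation, and $b(\Sigma)$ is the sum of the Betti numbers of a surface $\Sigma$.

We use three facts about the eta invariant $\eta(M)$ of the odd signature operator of a closed $3$-manifold $M$. It is additive under disjoint union and satisfies $\eta(\overline M)=-\eta(M)$.

First, by Atiyah, Patodi and Singer \cite[Theorem 4.14]{APS}, every $4$-manifold $W$ satisfies
\begin{equation}\label{eq:APS}
\eta(\partial W)=\frac13\int_W p_1-\sign(W).
\end{equation}
The Pontryagin form $p_1$ vanishes wherever the metric is locally a product of two surfaces, or of a $3$-manifold and an interval.

Second, \eqref{eq:APS} and the first variation of the Chern--Simons invariant \cite[\S6]{CS} give
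\begin{equation}\label{eq:variation}
\frac{d}{d\tau}\eta(M,g_\tau)=c_0\int_M\big\langle\Cot(g_\tau),\dot g_\tau\big\rangle\,d\!\vol .
\end{equation}
Here $c_0$ is a universal constant, and the Cotton--York tensor $\Cot$ is the curl of the Schouten tensor $\mathrm{Ric}-\frac14\mathrm{scal}\cdot g$.

Third, Cheeger and Gromov \cite{CG} proved that
\begin{equation}\label{eq:CG}
|\eta(M)|\le C\vol(M),
\end{equation}
where $C$ depends only on a two-sided bound for the sectional curvature and a positive lower bound for the injectivity radius.

The following extension of $\eta$ to manifolds with boundary is constructed in Appendix \ref{app}.

\begin{proposition}[Almost additive extension]\label{prop:phi}
There is a real function $\varphi$ on $3$-manifolds, invariant under orientation-preserving isometries, with these properties.
\begin{enumerate}
\item[\rm(i)] It equals $\eta$ on closed manifolds, is additive under disjoint union, and satisfies $\varphi(\overline X)=-\varphi(X)$.
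\item[\rm(ii)] Formula \eqref{eq:variation} holds for $\varphi$ if the metric is kept fixed near the boundary.
\item[\rm(iii)] If $X'$ is obtained by cutting $X$ along a closed surface with a Riemannian product neighbourhood, then $|\varphi(X)-\varphi(X')|\lesssim b(\partial X')$.
\end{enumerate}
\end{proposition}

Next we put smooth metrics on branched covers. Fix a smooth non-decreasing function $\chi$ on $[0,\infty)$ with $\chi(x)=x$ for $x\le\frac12$ and $\chi(x)=1$ for $x\ge2$. For an integer $d\ge1$ let the \emph{cap} $D_d$ be the disc with the metric
\begin{equation}\label{eq:cap}
dr^2+\varrho_d(r)^2d\theta^2,\qquad \varrho_d(r):=d\,\chi\Big(\frac{\sinh r}{d}\Big),\qquad 0\le r\le\operatorname{arsinh}(2d)+1 .
\end{equation}
It ends in a flat cylinder of circumference $2\pi d$. It is hyperbolic where $\sinh r\le d/2$. The remaining values of $r$ form an interval of bounded length, on which $\varrho_d/d$ lies in $[\frac12,1]$ and has bounded derivatives. Hence the caps have uniformly bounded geometry, and $D_d$ has area $O(d)$.

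\begin{definition}[Tangles and their covers]\label{def:cover}
{\rm(i)} A \emph{tangle} is a connected $3$-manifold $M$ with a properly embedded $1$-manifold $A$, the union of its \emph{strands}. We require that $A$ is the axis of a tube which is locally isometric to the product of $D_1$ with an interval.

{\rm(ii)} Let $\Omega$ be a finite set with an action of $\pi_1(M\setminus A)$. We write $M[\Omega]$ for the associated cover of $M$ branched over $A$. Outside the tube it carries the lifted metric. Over a segment $D_1\times I$ of the tube there is one solid cylinder for each cycle of the meridian on $\Omega$. It is given the metric of $D_d\times I$, where $d$ is the length of the cycle.

{\rm(iii)} We denote by $\nu(\Omega)$ the largest number of points of $\Omega$ moved by a meridian of a strand.
\end{definition}

The metric on $M[\Omega]$ is well defined because the caps are rotationally symmetric. If the action is trivial, then $M[\Omega]$ consists of $|\Omega|$ copies of $M$. If a sphere $S\subset M$ meets the strands transversally in $k$ points, the Riemann--Hurwitz formula bounds the topology of its preimage by
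\begin{equation}\label{eq:RH}
b(S[\Omega])\le2|\Omega|+k\,\nu(\Omega).
\end{equation}

We shall work with formal differences $V=\Omega^+-\Omega^-$, that is, in the Burnside ring. Its sum is the disjoint union, its product is the Cartesian product with the diagonal action, and an integer $n$ stands for $n$ fixed points. We call $V$ a \emph{virtual set} and put
\[
|V|:=|\Omega^+|-|\Omega^-|,\qquad \varphi(M[V]):=\varphi(M[\Omega^+])-\varphi(M[\Omega^-]).
\]
Any other additive function of $\Omega$ is extended in the same way. The result does not depend on how $V$ is written as a difference.

\section{Branched covers of torus knots}\label{sec:torus}

In this section $K\subset\Sp^3$ is isotopic to a regular orbit of the circle action $\lambda\cdot(z_1,z_2)=(\lambda^pz_1,\lambda^qz_2)$. The orbit space is a $2$-sphere with cone points of orders $p$ and $q$. Recall from \cite{BZ} that
\[
G:=\pi_1(\Sp^3\setminus K)=\langle x,y\mid x^p=y^q\rangle ,
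\]
where $x$ and $y$ are the exceptional orbits. The central element $h:=x^p$ is a regular orbit, and $\mu:=x^ay^b$ is a meridian if $aq+bp=1$. By a meridian in $G$ we mean any conjugate of $\mu^{\pm1}$.

We call a finite $G$-set \emph{admissible} if all cycles of $x$ have length $p$ and all cycles of $y$ have length $q$. Then $h$ acts trivially. Products of admissible sets are admissible.

\begin{lemma}[A sparsely branched cover]\label{lem:alpha}
There is an admissible $G$-set $\alpha$ with $|\alpha|=pq$ and $\nu(\alpha)\le p+q$. Moreover, no subgroup of $G$ generated by fewer than $p/2$ meridians contains $h$.
\end{lemma}

\begin{proof}
Let $\zeta\in\CC\setminus\{0\}$. Define linear maps on the basis $e_0,\dots,e_{pq-1}$ of $\CC^{pq}$ by
\[
U_1e_i:=\begin{cases}e_{i+1},&p\nmid i+1,\\ \zeta e_{i+1-p},&p\mid i+1,\end{cases}
\qquad
U_2e_i:=\begin{cases}e_{i+1},&q\nmid i+1,\\ e_{i+1-q},&q\mid i+1.\end{cases}
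\]
Then $U_1^p=\zeta$ and $U_2^q=1$. Thus $x\mapsto U_1^q$, $y\mapsto\zeta U_2^{-p}$ is a representation of $G$ in which $h$ acts as $\zeta^q$, and $\mu$ acts as
\[
U_1^{1-bp}\,\zeta^b\,U_2^{aq-1}=U_1U_2^{-1}.
\]
The maps $U_1$ and $U_2$ agree on all but at most $p+q$ basis vectors. So $\mu$ fixes all but at most $p+q$ basis vectors.

For $\zeta=1$ the group permutes the basis. This $G$-set is $\alpha$, and it is admissible because $p$ and $q$ are coprime.

Now choose $\zeta$ with $\zeta^q\ne1$. Each meridian fixes a subspace of codimension at most $2q$. Hence fewer than $p/2$ meridians have a common nonzero fixed vector, whereas $h$ has none.
\end{proof}

\begin{lemma}[Spheres with few punctures]\label{lem:sphere}
Let a smooth sphere $S\subset\Sp^3$ meet $K$ transversally in $k<p/2$ points. For one of the two balls $M$ bounded by $S$, the image of $\pi_1(M\setminus K)$ in $G$ is a proper subgroup generated by $k$ meridians. For the other ball the image is $G$.
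\end{lemma}

\begin{proof}
Let $G_1$, $G_2$ be the two images. Let $H$ be the image of $\pi_1(S\setminus K)$, which is generated by $k$ meridians. Van Kampen's theorem provides a surjection $G\to G_1*_HG_2$ whose composition with the natural map to $G$ is the identity. Hence $G=G_1*_HG_2$.

If $H$ were a proper subgroup of both factors, it would contain the centre of $G$; see \cite[\S4.2]{MKS}. But $h\notin H$ by Lemma \ref{lem:alpha}. So one factor equals $H\neq G$, and the other equals $G$.
\end{proof}

For a finite $G$-set $\Omega$ let $d(\omega)$ be the length of the cycle of $\mu$ through $\omega\in\Omega$, and put
\begin{equation}\label{eq:B}
B(\Omega):=\sum_{\omega\in\Omega}\Big(1-\frac1{d(\omega)^2}\Big)=\sum_{\text{cycles of }\mu}\Big(d-\frac1d\Big).
\end{equation}
This coefficient is familiar from Hirzebruch's signature formula for branched covers \cite{Hir}.

\begin{proposition}[Eta invariants of admissible covers]\label{prop:formula}
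Let $g$ be a metric for which $(\Sp^3,K)$ is a tangle. There is a real number $m=m(g)$ such that every admissible $G$-set $\Omega$ satisfies
\begin{equation}\label{eq:formula}
\eta(\Sp^3[\Omega])-|\Omega|\,\eta(\Sp^3,g)=-\frac{1+p^2+q^2}{3pq}\,|\Omega|+m\,B(\Omega)+\sigma(\Omega),
\end{equation}
where $|\sigma(\Omega)|\le|\Omega|$.
\end{proposition}

\begin{proof}
Let $T$ be the length of $K$. The tube around $K$ is the mapping torus of a rotation of $D_1$. It can therefore be identified with $D_1\times\R/T\Z$, equipped with
\begin{equation}\label{eq:twisted}
dr^2+\varrho_1(r)^2(d\theta+u\,dt)^2+dt^2
\end{equation}
for a constant $u=u_0$. Changing $u_0$ by multiples of $2\pi/T$ produces all framings of $K$, and we choose the framing given by the neighbouring orbits. After an orientation-preserving diffeomorphism of $\Sp^3$, the circle acts on the tube by translations in $t$.

\step1 We first treat a model metric $g'$. Give the orbit space an orbifold metric in which the image of the tube is $D_1$. Choose a connection for the circle action which is trivial over this disc. Let $g'$ be the associated metric with regular orbits of length $T$. On the tube it equals \eqref{eq:twisted} with $u=0$.

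Let $W$ be the associated disc orbibundle. Its metric is formed in the same way, with a rotationally symmetric fibre ending in a cylinder of circumference $T$. We orient it so that $\partial W=\overline{\Sp^3}$. The union of $W$ and a $4$-ball is the weighted projective plane $\mathbb P(1,p,q)$. Its tangent orbibundle is stably $\mathcal O(1)\oplus\mathcal O(p)\oplus\mathcal O(q)$, and $\int c_1(\mathcal O(1))^2=1/(pq)$. So the integral of $p_1$ over $\mathbb P(1,p,q)$ is $(1+p^2+q^2)/(pq)$. Applying \eqref{eq:APS} to the $4$-ball we obtain
\begin{equation}\label{eq:W}
\frac13\int_Wp_1=\frac{1+p^2+q^2}{3pq}-\eta(\Sp^3,g').
\end{equation}

The group $G/\langle h\rangle$ is the orbifold fundamental group of the orbit space punctured at the image of $K$. An admissible set $\Omega$ defines a cover of this orbifold without cone points. Filling in caps gives a closed surface, and $\Sp^3[\Omega]$ is a circle bundle over it. Let $W_\Omega$ be the associated disc bundle. It is a manifold with at most $|\Omega|$ components, each with $b_2=1$. Hence $\sigma(\Omega):=\sign(W_\Omega)$ satisfies $|\sigma(\Omega)|\le|\Omega|$.

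Over the caps both $W$ and $W_\Omega$ are products of two surfaces, so $p_1$ vanishes there. Elsewhere $W_\Omega\to W$ is a Riemannian orbifold covering of degree $|\Omega|$. By \eqref{eq:APS},
\[
-\eta(\Sp^3[\Omega])=\frac{|\Omega|}3\int_Wp_1-\sigma(\Omega).
\]
Together with \eqref{eq:W} this is \eqref{eq:formula} for $g'$, with $m=0$.

\step2 Let $U$ be the tube with the outer half of its cylindrical collar removed. Join $g'$ to $g$ by a path of metrics which equal \eqref{eq:twisted} on $U$, with $u=\tau u_0$ for $\tau\in[0,1]$. On the cover use the lifted metrics outside $U$. Over $U$ use, for a cycle of length $d$,
\[
dr^2+\varrho_d(r)^2\Big(d\theta+\frac ud\,dt\Big)^2+dt^2 .
\]
We differentiate the left-hand side of \eqref{eq:formula} by means of \eqref{eq:variation}. The contributions from outside $U$ cancel.

Over $U$ the metric is locally the product of $D_d$ with a line. Write $\varrho=\varrho_d$, and let $\kappa=-\varrho''/\varrho$ be the Gauss curvature. The Schouten tensor is $\frac\kappa2(g_{D_d}-dt^2)$. In the orthonormal frame $e_r,e_\theta,e_t$ of the product, its curl has only the entries $\Cot(e_\theta,e_t)=\Cot(e_t,e_\theta)=\kappa'/2$. Moreover $\dot g(e_\theta,e_t)=u_0\varrho/d$. The contribution per unit length is therefore
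\[
\frac{2\pi c_0u_0}{d}\int\kappa'\varrho^2\,dr=\frac{2\pi c_0u_0}{d}\int2\varrho''\varrho'\,dr=-\frac{2\pi c_0u_0}{d}.
\]
From this we subtract $d$ times the contribution of $D_1$. Summing over the cycles and integrating over $t$ and $\tau$ gives the term $mB(\Omega)$ with $m=2\pi c_0u_0T$.
\end{proof}

\section{A multiscale estimate for lattice knots}\label{sec:multi}

Let $K$ be a lattice polygon of any knot type with vertices in $\{0,\dots,2^J-1\}^3$. We redraw $K$ so that the blocks become nested balls, and then define a metric adapted to these balls.

\medskip
{\bf Cells.}\, Give $[0,1]$ level $J$. An interval of level $j\ge1$ has two children of level $j-1$, namely its second and its fourth fifth. A \emph{cube of level $j$} is a product of three intervals of level $j$. Cubes correspond to blocks, and we denote both by $Q$.

Move the lattice points to the centres of the cubes of level $0$, preserving the order in each coordinate, and keep the edges of $K$ straight. This does not change the knot type. Round off the edges and corners of all cubes slightly, in the same symmetric way. Each cube is then bounded by a smooth sphere $S_Q$, which meets $K$ in $k(Q)$ points.

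These spheres cut $\Sp^3=\R^3\cup\{\infty\}$ into \emph{cells} of three kinds: the outer ball, the balls of level $0$, and the \emph{junctions}, each of which is a cube with its eight children removed. The cells are the vertices of a tree whose edges are the spheres $S_Q$.

A \emph{window} of $Q$ is a round disc concentric with a face, whose diameter is $\frac45$ of the side length. In the junction of $Q$, a straight solid cylinder issues perpendicularly from each window of each child. We call it a \emph{cable}. Twelve \emph{inner} cables join two children. Twenty-four \emph{outer} cables end on $S_Q$, four in the interior of each window. The cables are disjoint, and the part of $K$ in the junction consists of straight segments running through cables from end to end.

\medskip
{\bf The metric.}\, We call a choice \emph{fixed} if, after rescaling $Q$ to unit size, it depends neither on $Q$ nor on $K$.

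A window of level $0$ is given the metric of $D_1$. A window of level $j\ge1$ contains four ends of cables. These receive the metric of a window of level $j-1$, and their complement receives a fixed metric. The complement of the windows in $S_Q$ also receives a fixed metric. We make these choices invariant under the symmetries of the square and of the cube. Near each separating circle the metric is to be a flat cylinder of circumference $2\pi$, with the Euclidean angle as angular coordinate. For a window $F$ we write $F^+$ for $F$ enlarged by a thin cylindrical collar.

On a junction we choose a metric which is a product near the boundary, is the product $F^+\times[0,1]$ on each slightly enlarged cable, and is fixed outside the cables. These prescriptions agree where they overlap.

A ball of level $0$ contains at most one arc of $K$, whose corner we round off. Finitely many fixed metrics suffice to make all these balls tangles with the prescribed boundary. On the outer ball any metric extending that of its boundary will do. The cells now fit together to a metric $g$ for which $(\Sp^3,K)$ is a tangle.

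\medskip
Choose one cell as the \emph{root} of the tree. For a cell $v$ let $M_v$ be the union of $v$ and its descendants. Thus $M_v=\Sp^3$ for the root, and $M_v$ is a ball otherwise. Let $k_v$ be the number of points of $K$ on $\partial v$.

\begin{theorem}[Multiscale estimate]\label{thm:multi}
Let $V$ be a virtual $\pi_1(\Sp^3\setminus K)$-set with $|V|=0$. For each cell $v$ write the restriction of $V$ to $\pi_1(M_v\setminus K)$ in any way as $\Omega_v^+-\Omega_v^-$, and put
\[
\Omega_v:=\Omega_v^+\sqcup\Omega_v^-,\qquad w_v:=|\Omega_v|+k_v\,\nu(\Omega_v).
\]
Then, for the metric $g$ and any choice of the root,
\begin{equation}\label{eq:multi}
|\eta(\Sp^3[V])|\lesssim\sum_vw_v .
\end{equation}
\end{theorem}

\begin{proof}
We use the following observation repeatedly. Suppose that $e$ is an additive function on isomorphism classes of finite $\pi_1(M_v\setminus K)$-sets. Then $e(V)=e(\Omega_v^+)-e(\Omega_v^-)$, and hence
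\begin{equation}\label{eq:principle}
|e(\Omega)|\lesssim|\Omega|+k_v\nu(\Omega)\ \text{ for all }\Omega\qquad\Longrightarrow\qquad|e(V)|\lesssim w_v .
\end{equation}
Note also that a piece over which all covers are trivial contributes nothing for $V$, since $|V|=0$. This applies to the outer ball, which we ignore from Step 2 on.

\step1 \emph{Cutting into cells.} Let
\[
e_v(\Omega):=\varphi(M_v[\Omega])-\varphi(v[\Omega])-\sum_{v'}\varphi(M_{v'}[\Omega]),
\]
where $v'$ runs over the immediate descendants of $v$. A cell has at most nine boundary spheres. So Proposition \ref{prop:phi}\,(iii) and \eqref{eq:RH} show that \eqref{eq:principle} applies to $e_v$. Summation over the tree yields
\begin{equation}\label{eq:cells}
\eta(\Sp^3[V])=\sum_v\varphi(v[V])+O\Big(\sum_vw_v\Big).
\end{equation}
We cannot yet apply \eqref{eq:CG}, because the cables have far too much volume. The next three steps remove them.

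\step2 \emph{Lids.} For a window $F$ we modify $F^+\times[0,3]$ as follows. Remove an open rotationally symmetric ball, a slight sideways enlargement of $F\times(1,2)$, and call it the \emph{hole}. Below the hole keep the product metric on $F\times[0,1]$, with the strands $(K\cap F)\times[0,1]$. Above the hole give $F\times[2,3]$ the metric of $D_1\times[2,3]$, with a single \emph{new strand} on its axis. On the remainder choose a fixed metric, the same for all windows, which is a product near the boundary of the hole and is unchanged near the boundary of $F^+\times[0,3]$.

We call the result the \emph{lid} of $F$. The complement of its strands deformation retracts onto $(F^+\setminus K)\times\{0\}$. Hence every cover of the punctured window extends uniquely over the lid.

Let $C_Q$ be $S_Q\times[0,3]$ with the lids of the six windows inserted. For a cell $v$, let $v^+$ be the tangle obtained by attaching $C_Q$, suitably oriented, along each boundary sphere $S_Q$ of $v$. Covers of $v$ extend uniquely over $v^+$.

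\step3 \emph{Cores.} Let $v$ be the junction of $Q$. We single out eighteen disjoint \emph{regions} in $v^+$.
\begin{itemize}
\item An \emph{inner region} consists of an enlarged inner cable and the lids at its two ends.
\item An \emph{outer region} consists of the lid of a window of $Q$, the four enlarged outer cables ending in this window, and the lids at their other ends.
\end{itemize}
Each region becomes a ball when its holes are filled. Push the boundary of this ball slightly inwards and round it off. The resulting sphere avoids the cables and their prolongations into the lids. It meets only new strands, two or five of them, and it crosses their tubes in discs $D_1\times\{t\}$.

By a fixed change of the metric away from the cables, the tubes and the boundary, we give these spheres product neighbourhoods. We make the same change in all regions of one kind, and in an inner region we make it symmetric under reflection in the middle cross-section. By Proposition \ref{prop:phi}\,(ii) this alters $\varphi(v^+[\Omega])$ by $O(|\Omega|)$.

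From now on a region means the part inside its sphere. The part of $v^+$ outside the eighteen spheres is the \emph{core} $v^\circ$. It is a fixed tangle, since everything that depends on $Q$ or $K$ lies in the regions. For a ball $v$ of level $0$ we put $v^\circ:=v^+$, and there are no regions. Up to isometry, the cores thus belong to a finite list independent of $K$.

Now cut $v^+$ in two ways: into $v$ and the $C_Q$, and into the core and the regions. In both cases the pieces have boundedly many boundary spheres. Each of them meets at most $k_v$ strands of $K$ and at most six new strands. By the Riemann--Hurwitz formula the Betti numbers of its preimage are $O(|\Omega|+k_v\nu(\Omega))$, where $\nu$ refers to the strands of $K$ only. Proposition \ref{prop:phi}\,(iii) and \eqref{eq:principle} give
\begin{equation}\label{eq:twoways}
\varphi(v[V])+\sum_{S_Q\subset\partial v}\pm\varphi(C_Q[V])=\varphi(v^\circ[V])+\sum_{\text{regions }R\subset v^+}\varphi(R[V])+O(w_v).
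\end{equation}

\step4 \emph{Cancellation.} We sum \eqref{eq:twoways} over all cells. Each $C_Q$ is attached to the two cells adjacent to $S_Q$, with opposite orientations, so its two terms cancel. The only exception is the largest cube, whose sphere misses $K$ and contributes nothing.

The reflection of an inner region fixes the middle cross-section, and the complement of the strands deformation retracts onto this punctured disc. The reflection therefore lifts to an orientation-reversing isometry of every cover, and $\varphi(R[V])=0$.

An outer region and its cover are determined by its window $F$ and the cover of $F\setminus K$. Suppose that $F$ faces a window $F'$ of the next cube of the same level. The Euclidean cylinder between $F$ and $F'$ meets $K$ only in segments parallel to its axis. So translation identifies the two punctured windows and their covers. The two outer regions extend in opposite directions and are mirror images of each other, so their terms cancel. If $F$ faces no cube of the same level, it misses $K$ and contributes nothing.

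Together with \eqref{eq:cells} this proves
\begin{equation}\label{eq:cores}
\eta(\Sp^3[V])=\varphi(X)+O\Big(\sum_vw_v\Big),\qquad X:=\bigsqcup_v\Big(v^\circ[\Omega_v^+]\sqcup\overline{v^\circ[\Omega_v^-]}\Big).
\end{equation}

\step5 \emph{Closing up.} For a closed surface $\Sigma$, let $[\Sigma]$ record for every connected oriented isometry type $S$ the number of components of type $S$ minus the number of type $\overline S$. This quantity is additive, and it vanishes exactly if $\Sigma$ has an orientation-reversing isometry. By additivity,
\[
[\partial X]=\sum_v\big[\partial v^\circ[V]\big].
\]
The boundary spheres of the cores are the tops of the $C_Q$, the spheres around the regions, and the boundaries of the holes in the lids attached to balls of level $0$. The first two kinds cancel by the symmetries of Step 4. The last kind cancels between facing windows, just as the outer regions do. Hence $[\partial X]=0$, and two copies of $X$ can be glued isometrically to form a closed oriented manifold $Z$.

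The cores come from a finite list, and the caps have uniformly bounded geometry and area $O(d)$. So the curvature and the injectivity radius of $Z$ obey absolute bounds, and
\[
\vol(Z)+b(\partial X)\lesssim\sum_v|\Omega_v| .
\]
By Proposition \ref{prop:phi} and \eqref{eq:CG} we get $2|\varphi(X)|\le|\eta(Z)|+O(b(\partial X))\lesssim\sum_vw_v$. In view of \eqref{eq:cores} the theorem is proved.
\end{proof}

\section{The lower bound}\label{sec:lower}

\begin{proof}[Proof of Theorem \ref{thm:cut}]
After a reflection we may assume that $K$ has the handedness used in Section \ref{sec:torus}. Take the cells and the metric $g$ of Section \ref{sec:multi}, the number $m=m(g)$ of Proposition \ref{prop:formula}, and the $G$-set $\alpha$ of Lemma \ref{lem:alpha}. Put
\[
n:=pq,\qquad E:=\sum_Qk(Q)\min\{k(Q),p\}.
\]
Each cell has at most nine boundary spheres and each sphere bounds two cells. Therefore
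\begin{equation}\label{eq:E}
\sum_vk_v\le\sum_vk_v\min\{k_v,p\}\lesssim E .
\end{equation}

\step1 \emph{Choice of the root.} If $k(Q)<p/2$, then by Lemma \ref{lem:sphere} exactly one side of $S_Q$ carries all of $G$. Call it the full side. Any two full sides have a cell in common, since otherwise one of them would lie in the side opposite to the other. Pairwise intersecting subtrees of a finite tree have a common vertex. We take as the root a cell that lies in all full sides.

Let $v$ be any other cell, and let $k\le k_v$ be the number of points of $K$ on $\partial M_v$. If $k<p/2$, the image of $\pi_1(M_v\setminus K)$ is generated by $k$ meridians, each of which moves at most $2q$ points of $\alpha$. If $k\ge p/2$, then $n\le2qk$. Let $\alpha_v\subset\alpha$ be the invariant set of points not fixed by $\pi_1(M_v\setminus K)$. In both cases
\begin{equation}\label{eq:nv}
n_v:=|\alpha_v|\le2q\min\{k_v,p\}.
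\end{equation}
For the root we put $\alpha_v:=\alpha$ and $n_v:=n$.

\step2 \emph{The framing.} Let $\beta$ be the $G$-set $\Z/n\Z$ on which $\mu$, $x$ and $y$ act by adding $1$, $q$ and $p$. It is admissible, and
\[
B(\beta)-B(\alpha)\ge n-\frac1n-(p+q)\ge\frac5{36}\,n .
\]
Apply Theorem \ref{thm:multi} to $\beta-\alpha$. We can always achieve $w_v\le2n(1+k_v)$. If $k_v=0$ and $v$ is not the root, then $\pi_1(M_v\setminus K)$ has trivial image in $G$ and we can take $w_v=0$. By \eqref{eq:E} we obtain $|\eta(\Sp^3[\beta-\alpha])|\lesssim n(1+E)$.

On the other hand, \eqref{eq:formula} shows that $\eta(\Sp^3[\beta-\alpha])=m\,(B(\beta)-B(\alpha))+O(n)$. Hence
\begin{equation}\label{eq:m}
|m|\lesssim1+E .
\end{equation}

\step3 \emph{The fibre product.} Now let
\[
V:=(\alpha-n)^2=\alpha\times\alpha-2n\,\alpha+n^2 .
\]
The restriction of $\alpha-n$ to $\pi_1(M_v\setminus K)$ is $\alpha_v-n_v$. In Theorem \ref{thm:multi} we may therefore use
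\[
\Omega_v^+=\alpha_v\times\alpha_v+n_v^2,\qquad\Omega_v^-=2n_v\,\alpha_v .
\]
Then $|\Omega_v|=4n_v^2$ and $\nu(\Omega_v)\le8qn_v$. If $v$ is not the root, \eqref{eq:nv} gives $w_v\lesssim q^2k_v\min\{k_v,p\}$. For the root the same holds with an additional term $O(n^2)$. Consequently
\begin{equation}\label{eq:upper-eta}
|\eta(\Sp^3[V])|\lesssim n^2+q^2E .
\end{equation}

\step4 \emph{Comparison.} Apply \eqref{eq:formula} to $\alpha\times\alpha$, and subtract $2n$ times the same formula for $\alpha$. This gives
\begin{equation}\label{eq:value-eta}
\eta(\Sp^3[V])=\frac{1+p^2+q^2}{3pq}\,n^2+m\,B(V)+O(n^2).
\end{equation}
With $f(d):=1-d^{-2}$ we have
\[
B(V)=\sum_{\omega,\omega'\in\alpha}\Big[f\big(\operatorname{lcm}(d(\omega),d(\omega'))\big)-f(d(\omega))-f(d(\omega'))\Big].
\]
A summand vanishes unless $\mu$ moves both $\omega$ and $\omega'$, so $|B(V)|\le8q^2$. Combining \eqref{eq:m}, \eqref{eq:upper-eta} and \eqref{eq:value-eta} we arrive at
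\[
\frac qp\,n^2\lesssim n^2+q^2E .
\]
Since $n=pq$, division by $q^2$ yields \eqref{eq:cut}.
\end{proof}

\begin{proposition}[Lower bound]\label{prop:lower}
A lattice polygon of type $T(p,q)$ has at least $c\,q\sqrt p$ edges, and $\rope(T(p,q))\ge c\,q\sqrt p$.
\end{proposition}

\begin{proof}
Ropelength and minimal lattice length agree up to absolute factors. In one direction one rounds the corners of a lattice polygon, and for the other see \cite{DEJ,D20}. So it suffices to consider a lattice polygon $K$ with $\ell$ edges.

Choose $J$ so large that $K$ can be placed in $\{0,\dots,2^{J-1}-1\}^3$, and translate it by a uniformly distributed vector from this set. For $j<J$, a given edge joins two different blocks of level $j$ with probability $2^{-j}$. No edge leaves the block of level $J$. A block $Q$ of level $j$ always has $k(Q)\le6\cdot4^j$. Hence the expected value of the sum in \eqref{eq:cut} is at most
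\[
\sum_{j\ge0}2\ell\,2^{-j}\min\{6\cdot4^j,p\}\lesssim\ell\sqrt p .
\]
For a suitable translation, Theorem \ref{thm:cut} thus gives $pq\le C_1(p^2+\ell\sqrt p)$ with an absolute constant $C_1$.

If $q\ge2C_1p$, this implies $\ell\ge q\sqrt p/(2C_1)$. If $q<2C_1p$, then $q\sqrt p\lesssim((p-1)q)^{3/4}$, and the claim follows from \eqref{eq:general}.
\end{proof}

\section{The upper bound}\label{sec:upper}

We pack $p$ strands into a bundle of radius of order $\sqrt p$ and twist it, as in \cite{CKS98,DE98}. Only the fractional part of the twist needs some care. Call a $p$-tuple of points in $\R^2$ \emph{ordered} if it is strictly increasing in the lexicographic order.

\begin{lemma}[Reordering without braiding]\label{lem:order}
Any two ordered $p$-tuples in $\Z^2\cap[-w,w]^2$ are joined by a motion through ordered tuples with duration at most $6w$, speeds at most $1$, and mutual distances at least $\frac12$.
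\end{lemma}

\begin{proof}
Let the tuples be $(a_i,b_i)_i$ and $(a_i',b_i')_i$. We use three linear moves. First take $a_i$ to $\frac12(a_i+a_i')$, then take $b_i$ to $b_i'$, and finally take the first coordinate to $a_i'$.

Let $i<j$. The first coordinate of the $i$-th point never exceeds that of the $j$-th. During the first move the two differ by at least $\frac12$ unless $a_i=a_j$, in which case $b_j-b_i\ge1$. The third move is symmetric to the first. During the second move they differ by at least $\frac12$ unless $a_i=a_j$ and $a_i'=a_j'$. In that case the second coordinate of the $j$-th point exceeds that of the $i$-th by at least $1$ throughout.
\end{proof}

\begin{proposition}[Upper bound]\label{prop:upper}
One has $\rope(T(p,q))\lesssim q\sqrt p$.
\end{proposition}

\begin{proof}
Write $q=kp+r$ with $k\ge1$ and $0<r<p$. The knot $T(p,q)$ is the closure of the braid $\delta^q$, where $\delta=\sigma_1\cdots\sigma_{p-1}$. The braid $\delta^p$ is the full twist. In $\delta^r$, a group of $r$ strands makes a full twist and crosses over the other $p-r$ strands.

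\step1 Ordered tuples form a convex set. So a motion between two of them determines a braid, and a motion through ordered tuples contributes nothing to it. Put $w:=\lceil\sqrt p\,\rceil$. Place $r$ and $p-r$ lattice points in the discs of radius $w$ about $(-2w,0)$ and $(2w,0)$, respectively, and perform four motions, with all rotations in the same sense.

First turn the first disc once about its centre. Next exchange the two discs by translating them along half circles about the origin. Then return to the initial set of points by Lemma \ref{lem:order}. Finally turn the whole configuration $k$ times about the origin.

This realizes $\delta^q$, up to mirror image. The trajectories $z_i(t)\in\CC$ satisfy $|z_i|\le5w$, $|z_i'|\le1$ and $|z_i-z_j|\ge\frac12$, and the motion takes time $T\lesssim kw$. By waiting at the end we may assume $T\ge20\pi w$.

\step2 Continue the motion periodically, and convolve the trajectories with a fixed mollifier supported in $[-\frac18,\frac18]$. The braid is unchanged, and now $|z_i''|\lesssim1$ and $|z_i-z_j|\ge\frac14$. With $\varrho:=T/(2\pi)\ge10w$, the map
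\[
(z,t)\mapsto\big((\varrho+\operatorname{Re}z)\cos(t/\varrho),\ (\varrho+\operatorname{Re}z)\sin(t/\varrho),\ \operatorname{Im}z\big)
\]
embeds $\{|z|\le5w\}\times\R/T\Z$ in $\R^3$. Its bilipschitz constant and its second derivatives obey absolute bounds.

The image of the trajectories is a curve $\gamma$ of type $T(p,q)$ with curvature $O(1)$ and length $O(pT)=O(q\sqrt p)$. Two of its points whose distance $d$ is below a small absolute constant are joined by a subarc of length $O(d)$. Their chord is thus almost tangent to $\gamma$. The thickness is the smaller of the least radius of curvature and half the length of the shortest doubly normal chord \cite{LSDR}. Hence $\triangle[\gamma]$ is bounded below by an absolute constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:exponents}]
The theorem follows from Propositions \ref{prop:lower} and \ref{prop:upper} and the comparability of ropelength and lattice length. If $q$ is comparable to $p^t$, then the ropelength is comparable to $p^{t+1/2}$ and the crossing number to $p^{t+1}$. For bounded $p$ both are comparable to $q$.
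\end{proof}

\appendix

\section{Cutting and pasting eta invariants}\label{app}

The two lemmas below are versions of Wall's estimate for the non-additivity of the signature \cite{Wall}. Note first that $\eta$ depends continuously on the isometries used to glue boundary components. Indeed, a small change of such an isometry can be absorbed in a small change of the metric on a collar, and then \eqref{eq:variation} applies.

\begin{lemma}[Mapping tori]\label{lem:torus}
Let $f$ be an orientation-preserving isometry of a closed connected surface $S$. Its mapping torus $N_f$, with the locally product metric, satisfies $|\eta(N_f)|\le2b(S)$.
\end{lemma}

\begin{proof}
A flat $S$-bundle with isometric monodromy over a surface is locally a product, so $p_1=0$. Applying \eqref{eq:APS} to such a bundle over an annulus shows that $e(f):=\eta(N_f)$ does not depend on the length of the base circle.

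The bundle over a pair of pants with monodromies $f$, $f$, $f^{-2}$ has $b_2\le2b(S)$. Hence $|e(f^2)-2e(f)|\le2b(S)$. The isometry group of $S$ is compact, so $s:=\sup|e|$ is finite. It satisfies $2s\le s+2b(S)$.
\end{proof}

\begin{lemma}[Regluing]\label{lem:reglue}
Let $M$ and $M'$ be closed manifolds obtained from one $3$-manifold $X$ by gluing its boundary components in pairs, in two different ways, through orientation-reversing isometries. Then $|\eta(M)-\eta(M')|\lesssim b(\partial X)$.
\end{lemma}

\begin{proof}
Form $W$ from $X\times[0,3]$ by gluing $\partial X\times[0,1]$ in the first way and $\partial X\times[2,3]$ in the second. With a suitable orientation, $\partial W=\overline M\sqcup M'\sqcup N$. Here $N$ is assembled from $\partial X\times[1,2]$ and is a union of mapping tori of isometries. By Lemma \ref{lem:torus}, $|\eta(N)|\lesssim b(\partial X)$.

Let $X_0$ be $X$ without a product collar. The part of $W$ outside $X_0\times[0,3]$ consists of flat surface bundles with isometric monodromy, over base surfaces made of rectangles. We alter the metrics of the bases near the curves that lie under $N$, so that they become smooth products there. Then $p_1=0$ on all of $W$.

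By the Mayer--Vietoris sequence, the image of $H_2(X\times[0,3];\R)$ has codimension at most $b_1(\partial X)$ in $H_2(W;\R)$. This image is carried by $\partial W$, so it lies in the radical of the intersection form. Thus $|\sign(W)|\le b_1(\partial X)$, and \eqref{eq:APS} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:phi}]
For each isometry class of closed connected orientable surfaces, taken without orientation, fix a Riemannian handlebody bounded by it. Given $X$, attach the corresponding handlebody to each boundary component and extend the orientation of $X$. Choose the gluing maps independently, according to Haar measure on the set of all isometries. Let $\varphi(X)$ be the expected value of $\eta$ of the resulting closed manifold. Isometry invariance and properties (i) and (ii) are immediate.

For (iii), let $X'$ arise by cutting along $\Sigma$, and close up $X'$ at random. Reglue the pieces so that the two copies of $\Sigma$ are rejoined, and the handlebodies that were attached to them are glued to each other. By Lemma \ref{lem:reglue} this changes $\eta$ by $O(b(\partial X'))$.

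The result is a random closure of $X$ together with one union of two handlebodies for each component of $\Sigma$. Exchanging the two gluing maps of such a union reverses its orientation, so its eta invariant has expectation zero. Taking expectations proves (iii).
\end{proof}

\end{document}
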